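\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\title{Zero-sum absorption in intervals: A proof of the graceful tree conjecture for large bounded degree trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tree on $n$ vertices is graceful if its vertices can be labelled bijectively by $0,\dots,n-1$ so that the absolute differences along its edges are distinct. The graceful tree conjecture, which dates from the 1960s, asserts that all trees are graceful. We prove it for all sufficiently large trees of bounded maximum degree. We also prove it, with no assumption on degrees, for all trees with at most $\eps n$ leaves, where $\eps>0$ is an absolute constant.
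\end{abstract}

\section{Introduction}

A \textbf{graceful labelling} of an $n$-vertex tree $T$ is a bijection $\psi\colon V(T)\to\{0,\dots,n-1\}$ for which the numbers $|\psi(u)-\psi(v)|$, $uv\in E(T)$, are $1,\dots,n-1$. Rosa \cite{rosa} introduced these labellings because each of them yields a cyclic decomposition of $K_{2n-1}$ into copies of $T$. The central problem about them is the following (see the survey \cite{gallian}).

\begin{conjecture}[The graceful tree conjecture]\label{conj}
Every tree has a graceful labelling.
\end{conjecture}

Exact results have come from explicit constructions for trees of special shapes. These include caterpillars \cite{rosa}, trees with at most four leaves \cite{hkr} and trees of diameter at most five \cite{hh}. The conjecture is open even for spiders, that is, subdivided stars; see Shan and Zhong \cite{sz} for recent progress.

For general trees there are two approximate results. Adamaszek, Allen, Grosu and Hladk\'y \cite{aagh} showed that trees of maximum degree $o(n/\log n)$ can be labelled with distinct differences if $(1+o(1))n$ labels are allowed. Letzter, Pokrovskiy and Williams \cite{lpw} showed that every tree has a bijective labelling with $(1-o(1))n$ distinct differences. Probabilistic methods have given exact answers to neighbouring questions, such as Ringel's conjecture for large $n$ \cite{mps,ks} and harmonious labellings of bounded degree trees \cite{mp}. Those questions have a cyclic symmetry which graceful labellings lack. As far as we know, Conjecture~\ref{conj} was open for large trees of maximum degree three. We settle the bounded degree case for large trees.

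\begin{theorem}\label{thm:main}
For every $\Delta$, all sufficiently large trees of maximum degree at most $\Delta$ are graceful.
\end{theorem}

The harder half of the proof concerns trees with few leaves, and there the degrees play no role.

\begin{theorem}\label{thm:few}
There is an absolute constant $\eps>0$ such that every $n$-vertex tree with at most $\eps n$ leaves is graceful.
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:few}, there is an absolute constant $C$ such that every tree becomes graceful when its edges are replaced by paths of arbitrary lengths at least $C$. Likewise, every spider whose legs have average length at least $C$ is graceful. We do not compute the constants.
\end{remark}

\begin{remark}
Our main tool is the zero-sum absorption method which M\"uyesser \cite{muy} used to prove the Friedlander--Gordon--Tannenbaum conjecture for large groups. Section~\ref{sec:idea} explains what we take from that paper and what has to be added.
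\end{remark}

\section{Main lemma and overview of the proof}

\subsection{Depths, slots and instances}

Each vertex will be declared \textbf{left} or \textbf{right}. A left vertex with label $x$ has \textbf{depth} $x$, and so does a right vertex with label $n-1-x$. The \textbf{slot} of an edge $uv$ is $n-1-|\psi(u)-\psi(v)|$. A bijective labelling is graceful when the slots are $0,\dots,n-2$. An edge from a left vertex of depth $a$ to a right vertex of depth $b$, where $a+b\le n-2$, has slot $a+b$. This leads to the following additive problem.

Let $I=[-N,N]\cap\mathbb Z$. An \textbf{instance} consists of a forest $F$ with a bipartition $(A,B)$, an independent set $R$ of \textbf{fixed} vertices with integer values $x_v$, and sets $X,Y,S\subseteq I$ with
\[
|X|=|A\setminus R|,\qquad |Y|=|B\setminus R|,\qquad |S|=e(F).
\]
The values on $A\cap R$ are distinct and lie outside $X$, and those on $B\cap R$ are distinct and lie outside $Y$. The other vertices are \textbf{free}, and none of them is isolated. A \textbf{solution} assigns the values in $X$ to $A\setminus R$ and those in $Y$ to $B\setminus R$, bijectively, so that $\{x_u+x_v:uv\in E(F)\}=S$. We regard $X$, $Y$ and $S$ as lying in three disjoint copies of $I$. Elements of the first two copies are \textbf{labels}, and those of the third are \textbf{slots}.

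For an integer $d$, put
\[
\Theta_d=\sum S-\sum_{v\in R}\deg(v)x_v-d\sum X-d\sum Y .
\]
Any solution satisfies $\Theta_d=\sum_{v\notin R}(\deg(v)-d)x_v$. We consider two kinds of instance which meet the resulting necessary condition.
\begin{itemize}
\item An instance is \textbf{bare} if all free vertices have degree $2$ and $\Theta_2=0$. In this case we put $d_0=2$.
\item It is \textbf{$\alpha$-leafy} if each of $A,B$ contains at least $\alpha N$ free leaves, and $\Theta_1$ is divisible by $g=\gcd\{\deg(v)-1:v\notin R\}$. In this case we put $d_0=1$.
\end{itemize}

\subsection{The window lemma}

A \textbf{random pair} $(X^*,Y^*)$ consists of two subsets of $I$, each including every element with probability $1/2$. We allow two models. In the first, all choices are independent. In the second, exactly one of $a\in X^*$ and $b\in Y^*$ holds whenever $a,b\in I$ and $a+b=N+1$, and the choices are otherwise independent. ``With high probability'' refers to $N\to\infty$.

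\begin{lemma}[Window lemma]\label{lem:window}
For all $\Delta\ge2$ and $\alpha>0$ there is $\delta>0$ such that a random pair has the following property with high probability. A bare or $\alpha$-leafy instance has a solution provided that $\Delta(F)\le\Delta$, that $|x_v|\le 3N/4$ for all $v\in R$, and that
\[
|R|,\ |X\triangle X^*|,\ |Y\triangle Y^*|,\ |I\setminus S|\le\delta N .
\]
\end{lemma}

From this lemma we deduce Theorem~\ref{thm:few} and the next statement.

\begin{proposition}\label{prop:many}
For all $\Delta$ and $\eps>0$, every sufficiently large $n$-vertex tree with maximum degree at most $\Delta$ and at least $\eps n$ leaves is graceful.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps$ from Theorem~\ref{thm:few}. Apply that theorem if $T$ has at most $\eps n$ leaves, and Proposition~\ref{prop:many} otherwise.
\end{proof}

\subsection{Overview of the proof}\label{sec:idea}

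In \cite{muy}, small gadgets are described by linear forms in free variables, which guarantees many disjoint copies of them inside random sets. They are joined along Montgomery's robustly matchable graphs \cite{mont} to absorb tuples with a common sum. A cover-down step then extends this to arbitrary zero-sum sets. We prove Lemma~\ref{lem:window} by the same scheme, with the pairs $\{x,-x\}$ as our tuples. Our selectors follow the vertex- and colour-switchers of \cite{muy}. One difference is that single labels cannot in general be switched here, because a bare instance imposes a sum condition on labels as well as slots. The converters and wheels of Section~\ref{sec:absorb} deal with this.

The method cannot be applied to the whole tree at once. Only one pair of labels gives slot $0$, only two give slot $1$, and so on. Moreover, in a tree with few leaves almost every edge must join two vertices of nearly equal depth. We therefore cover the first few slots by a modification of Rosa's zigzag labelling of a path. The remaining labels and slots are divided into overlapping \textbf{windows}, each of which is an instance. Placing adjacent vertices in nearly opposite intervals is also the basis of \cite{aagh}.

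For leafy instances we may choose the widths of the windows as we please. For bare instances, the condition $\Theta_2=0$ dictates them. The squared width follows a potential $\Psi$ which is raised by branch vertices of small depth and lowered by leaves of small depth. In Section~\ref{sec:few} we place these vertices so that the windows are always wide enough.

\subsection{Organisation of the rest of the paper}

Sections~\ref{sec:prelim}--\ref{sec:absorb} prove Lemma~\ref{lem:window}. Section~\ref{sec:chain} shows how to join windows together, and Section~\ref{sec:cases} proves Proposition~\ref{prop:many} and Theorem~\ref{thm:few}. We finish with some remarks in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Probabilistic and combinatorial tools}

We use the inequalities of Chebyshev and McDiarmid, the symmetric local lemma, and the following two results.

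\begin{theorem}[Kahn \cite{kahn}]\label{thm:kahn}
For all $k$ and $\eta>0$ there is $\zeta>0$ with the following property. Let $\omega$ be a fractional matching in a hypergraph whose edges have size at most $k$. Suppose that the edges through any two distinct vertices have total weight at most $\zeta$. Then there is a matching of size at least $(1-\eta)\sum_e\omega(e)$.
\end{theorem}

\begin{lemma}[Montgomery \cite{mont}]\label{lem:template}
For large $h$ and $0\le k\le h$, there is a bipartite graph of maximum degree at most $100$ with classes $W$ and $W_1\sqcup W_2$, where $|W|=3h$, $|W_1|=2h$ and $|W_2|=h+k$, such that deleting any $k$ vertices of $W_2$ leaves a graph with a perfect matching.
\end{lemma}

\subsection{Finding gadgets}

Fix $\Delta$ and $\alpha$. Put $K=1000\Delta$, $J=25$, $\rho_r=(2/3)^r$ and $\rho=10^{-4}>\rho_J$. Choose constants
\[
\delta\ll 1/L\ll\eta\ll p_0\ll\lambda_1\ll p_1\ll\dots\ll\lambda_J\ll p_J\ll q\ll\gamma\ll\beta\ll\alpha,1/\Delta,
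\]
and let $N$ be large. Implicit constants depend only on $\Delta$ and $\alpha$.

A \textbf{pair} is a set $\{j,-j\}$, $1\le j\le N$, in one of the three copies of $I$. Give each pair at most one tag, independently. For $0\le r\le J$, it gets tag $r$ with probability $p_r$ if $j\le\rho_rN$. It is tagged \textbf{flexible} with probability $q$ if $j\le N/100$. Untagged pairs are \textbf{plain}.

The elements of $X^*$, $Y^*$ and the slot copy of $I$ are thereby divided into \textbf{pools}. The pool with tag $r$ is \textbf{reserve $r$}. Reserve $r$, the flexible pool and the plain pool have \textbf{parameters} $p_r,q,1/2$ and \textbf{ranges} $\rho_rN,N/100,N$, respectively. With high probability, reserve $r$ has $(p_r\rho_r+o(1))N$ elements in each label copy and twice as many slots, up to $o(N)$. Also with high probability, $X^*$, $Y^*$ and each reserve in each copy have sum $o(N^2)$.

A \textbf{pattern} is a list of at most $K$ integer forms $t\mapsto at+b$ with $1\le|a|\le K$, each assigned to one copy of $I$. Forms in the same copy must be distinct. A form in the first copy and a form in the second must not have sum identically $N+1$.

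\begin{lemma}\label{lem:pattern}
With high probability the following holds. Take a pool with parameter $p$, a pattern, and an interval $U$ of at least $\eta N/K$ integers on which the forms are bounded in absolute value by the range of the pool. Forbid any $(p/2)^K|U|/4K$ elements. Then for some $t\in U$ the forms give distinct elements of the pool, none of them forbidden.
\end{lemma}

\begin{proof}
For all but $O(1)$ values of $t$, the forms give distinct nonzero elements, two of them form a pair only if the forms are opposite, and no two are coupled by the random pair. For such $t$, all these elements lie in the pool with probability at least $(p/2)^K$. Each random choice affects $O(1)$ values of $t$. By McDiarmid's inequality and a union bound over $N^{O(1)}$ cases, at least $(p/2)^K|U|/2$ values of $t$ succeed. A forbidden element rules out at most $K$ of them.
\end{proof}

We always forbid the elements already taken and those outside $X$, $Y$ and $S$. The hierarchy leaves room for this. The condition involving $N+1$ will be automatic: whenever a pattern has forms in both label copies, either they are less than $N/2$ in absolute value, or there are just two and their sum is a slot.

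\section{Nibble with holes}\label{sec:nibble}

Removing an absorber leaves holes over which we have little control. We correct for them by adjusting weights, in the spirit of \cite{bklmo}.

\begin{lemma}\label{lem:frac}
With high probability the following holds. Let $X'\subseteq X^*$, $Y'\subseteq Y^*$ and $S'\subseteq I$ each omit $O(\gamma N)$ elements. Suppose that $2|X'|$ and $2|Y'|$ equal $|S'|+O(N/L)$, and that $\sum S'-2\sum X'-2\sum Y'=O(N^2/L)$. Then there is a random $(a,b)\in X'\times Y'$ with $a+b\in S'$, taking each value with probability $O(N^{-2})$, such that the distributions of $a$, $b$ and $a+b$ are pointwise $1+O(1/L)$ times uniform on $X'$, $Y'$ and $S'$.
\end{lemma}

\begin{proof}
Let $V=X^*\sqcup Y^*\sqcup I$ and $V'=X'\sqcup Y'\sqcup S'$. A \textbf{triple} is $e=(a,b,a+b)\in X^*\times Y^*\times I$. Put $\varrho(e)=\max(|a|,|b|,|a+b|)$, and call $e$ \textbf{good} if $\varrho(e)\ge N/100$. For a function $\phi=(f_1,f_2,h)$ on $V$, write $\phi(e)=f_1(a)+f_2(b)+h(a+b)$. Let $\mathcal K$ be the three-dimensional space of functions $(c_1+ca,\,c_2+cb,\,-c_1-c_2-cs)$, which vanish on all triples. We write $\|\cdot\|$ for the $\ell^1$ norm.

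\emph{Stability.} Let $E=N^{-1}\sum_{e\text{ good}}|\phi(e)|$. We show that $\phi$ is within distance $O(E)$ of $\mathcal K$.

Let $M=\lfloor N/10\rfloor$ and $\partial_uh(s)=h(s+u)-h(s)$. With high probability, whenever $|u|,|v|\le M$ and $s,s+u,s+v,s+u+v\in I$, there are $\Omega(N)$ choices of $(a,b)$ with $a+b=s$ such that all of $\{a,a+u\}\times\{b,b+v\}$ give good triples. The alternating sum of $\phi$ over these four triples is $\partial_u\partial_vh(s)$. Let $E_u$ be the average of $\|\partial_u\partial_vh\|$ over $|v|\le M$. By double counting, the average of $E_u$ over $|u|\le M$ is $O(E)$.

A function $k$ on an interval of length between $M$ and $30M$ is within distance $O(M^{-1}\sum_{v=1}^{M}\|\partial_vk\|)$ of a constant. To see this, split the interval into $O(1)$ blocks of length at most $M/2$ and compare consecutive blocks. Hence $\|\partial_uh-m_u\|=O(E_u)$ for some constants $m_u$. Choose $u_0\in[M/2,M]$ with $E_{u_0}=O(E)$, and subtract a member of $\mathcal K$ to make $m_{u_0}=0$. For $1\le u\le M$ we have
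\[
\sum_{s=0}^{u_0-1}\partial_uh(s)=\sum_{s=0}^{u-1}\partial_{u_0}h(s).
\]
So $u_0|m_u|$, and therefore $\|\partial_uh\|$, is $O(E_u+E)$. Thus $h$ is within $O(E)$ of a constant, which we may take to be $0$.

It follows that $\sum_{e\text{ good}}|f_1(a)+f_2(b)|=O(NE)$. With high probability, any $a,a'\in X^*$ with $|a'|\le N/10$ form good triples with $\Omega(N)$ common elements $b$. Averaging over $a'$ shows that $f_1$ is within $O(E)$ of a constant, and again we may take it to be $0$. Each $b$ is in $\Omega(N)$ good triples, so $\|f_2\|=O(E)$, as required.

Now let $\phi$ be a function on $V'$ whose norm cannot be decreased by adding a member of $\mathcal K$, and extend it by zero. Each element lies in $O(\gamma N)$ triples that meet another element outside $V'$. Such triples therefore contribute $O(\gamma\|\phi\|)$ to $E$. As $\gamma$ is small, we obtain
\begin{equation}\label{eq:stab}
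\|\phi\|=O\Bigl(N^{-1}\sum_{e\subseteq V',\ e\text{ good}}|\phi(e)|\Bigr).
\end{equation}

\emph{Weights.} For $0\le a\le N$, the sum of $\max(|a|,|b|,|a+b|)$ over all $b$ with $b,a+b\in I$ is $2\sum_{j=a+1}^Nj+a(a+1)=N(N+1)$. By symmetry the same holds for any fixed value of any coordinate. (This is the discrete form of a known coupling of three uniform variables with constant sum.) Give each triple in $V'$ weight $4\varrho(e)/N^2$. With high probability, the total weight at each element is $\tau+O(\gamma)$, where $\tau=2$ on labels and $\tau=1$ on slots.

By hypothesis, the projection $\tau'$ of $\tau$ onto the orthogonal complement of $\mathcal K$ in $\mathbb R^{V'}$ is $\tau+O(1/L)$ pointwise. Let $z$ be $\tau'$ minus the vector of total weights. Then $z\perp\mathcal K$ and $\|z\|_\infty=O(\gamma)$. By \eqref{eq:stab}, every $\phi$ satisfies
\[
\langle z,\phi\rangle\le O(\gamma/N)\sum_{e\subseteq V',\ e\text{ good}}|\phi(e)|.
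\]
By linear programming duality, changing the weight of each good triple by $O(\gamma/N)$ makes the total weights exactly $\tau'$. Good triples had weight $\Omega(1/N)$, so the weights stay nonnegative. Normalising them proves the lemma.
\end{proof}

\section{Zero-sum absorption}\label{sec:absorb}

Assume that all the high probability events above hold, and take an instance as in Lemma~\ref{lem:window}. Note that $F$ has $O(\delta N)$ components.

Choose a set $Z$ of $O(N/L)$ free vertices, containing all neighbours of $R$, such that the components of $F-R-Z$ have at most $L$ vertices. Call these components \textbf{pieces}. There are $O(N/L)$ pieces, and $O(N/L)$ edges lie outside them. Greedily choose $\Omega(N)$ free vertices of degree $d_0$ in each of $A$ and $B$, called \textbf{sites}, with these properties:
\begin{itemize}
\item sites are at distance at least $6$ from each other;
\item all vertices within distance $2$ of a site lie in its piece;
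\item within each class, the neighbours of the sites all have the same degree, which is at least $2$.
\end{itemize}

Divide the pieces at random into families $\cA,\cP_1,\dots,\cP_J,\cN$, using probabilities $\gamma,\lambda_1,\dots,\lambda_J$ for all but the last. We may assume that a family of probability $\lambda$ has $\lambda N+O(N/L)$ vertices in each class, $2\lambda N+O(N/L)$ edges, and $\Omega(\lambda N)$ sites in each class. By moving $O(1)$ pieces, we also ensure that every degree of a free vertex occurs in $Z$ or $\cP_1$. Put
\[
m=\Bigl\lfloor\Bigl(\sum_rp_r\rho_r-\sum_r\lambda_r\Bigr)N/2\Bigr\rfloor .
\]

\begin{lemma}[Zero-sum absorption]\label{lem:absorb}
There are sets $X_0\subseteq X$, $Y_0\subseteq Y$, $S_0\subseteq S$ disjoint from the reserves, and values $x_v\in[-N/10,N/10]$ on a set $V_0$ of vertices of $\cA$ which includes those adjacent to $Z$, such that the following hold.
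\begin{enumerate}[label=(\alph*)]
\item $\cA$ has $|X_0|+2m$ vertices in $A$, $|Y_0|+2m$ vertices in $B$, and $|S_0|+4m$ edges.
\item $\sum X_0+\sum Y_0=\sum_{V_0}x_v$ and $\sum S_0=\sum_{V_0}\deg_{\cA}(v)x_v$. Moreover, $\sum_{V_0}(\deg(v)-2)x_v=O(N)$.
\item Let $X_1,Y_1,S_1\subseteq[-\rho N,\rho N]$ be disjoint from $X_0,Y_0,S_0$ respectively and have sizes $2m,2m,4m$. If $\sum S_1=d_0(\sum X_1+\sum Y_1)$, then the values extend to all of $\cA$ so as to use exactly the labels $X_0\cup X_1$, $Y_0\cup Y_1$ and the slots $S_0\cup S_1$.
\end{enumerate}
\end{lemma}

Each gadget below uses its own sites in $\cA$. It leaves some vertices \textbf{empty}, gives values to their neighbours, and may \textbf{set aside} further elements. These values and elements come from the plain pool. A \textbf{flexible pair} is a pair whose two members lie in the flexible pool and in $X$, $Y$ or $S$, as appropriate. There are $\Theta(qN)$ flexible pairs in each copy.

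\subsection{Switchers and selectors}

A \textbf{socket} consists of two empty sites $u,u'$ in the same class. Their neighbours have values $t_1,\dots,t_{d_0}$ and $t'_1,\dots,t'_{d_0}$. \textbf{Filling} it with $x$ means putting $x_u=x$ and $x_{u'}=-x$, which uses the slots $t_i+x$ and $t_i'-x$. If $t_i'=-t_i$, these two slots form a pair. If $t_i'=t_i+x+x'$, we call $i$ \textbf{neutral} for $x,x'$. In that case filling with $x$ and filling with $x'$ use the same two slots $t_i+x$ and $t_i+x'$, and we set them aside.

A \textbf{switcher} for two distinct pairs $\pm y,\pm y'$ in one copy is a gadget which can be completed using exactly its set-aside elements and either one of the two pairs.
\begin{itemize}
\item For labels, take a socket in which every $i$ is neutral for $y,y'$.
\item For slots, take a socket in $A$ with $t_1'=-t_1$, and put $x=y-t_1$ and $x'=y'-t_1$. If $d_0=2$, make $i=2$ neutral for $x,x'$. Set aside $\pm x,\pm x'$ and add a label switcher for them. Filling the socket with $x$ uses $\pm y$, and the label switcher then uses $\pm x'$. The other choice is symmetric.
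\end{itemize}

A \textbf{selector} for pairs $\pm y_1,\dots,\pm y_l$ in one copy, where $l\le100$, is a gadget which can likewise use any one of them. Take a socket with $t_i'=-t_i$ for all $i$. Put $x_j=y_j$ if the $y_j$ are labels, and $x_j=y_j-t_1$ if they are slots. Form a table of pairs whose $j$th row is
\[
\pm x_j,\ \pm(x_j+t_1),\ \dots,\ \pm(x_j+t_{d_0}).
\]
One column is $\pm y_1,\dots,\pm y_l$. Set aside every other column, and add a switcher for each two consecutive entries in it. Filling the socket with $x_j$ uses row $j$. The $l-1$ switchers of a column can then use all its other entries.

To build these gadgets, choose the variables $t_i\in[-\beta N,\beta N]$ one at a time. At each step the new elements are distinct nonconstant forms in the new variable, so Lemma~\ref{lem:pattern} applies. If all $|y_j|\le N/100$, then all elements involved are at most $N/10$ in absolute value.

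\subsection{Converters and wheels}

These gadgets are completed with flexible pairs, once the sets in (c) are known. A \textbf{token} is a slot which they still have to use. Initially the tokens are the elements of $S_1$. When a gadget uses only one member of a flexible pair of slots, the other member becomes a token. All tokens will have absolute value at most $4\rho N$.

A \textbf{converter} consists of two sites $u,u'$ in the same class and their neighbours $v_i,v_i'$ ($i\le d_0$), all empty. The other neighbours of $v_i$ get values in $[5\rho N,6\rho N]$, and those of $v'_i$ get the negatives of these values.

Suppose we are given labels $x,x'$ in this class with $|x|,|x'|\le\rho N$ and $x+x'\ne0$. Put them on $u,u'$, and put $b_i,-b_i$ on $v_i,v_i'$. By Lemma~\ref{lem:pattern}, we can choose $|b_i|\le\rho N$ so that
\[
\pm b_i,\qquad \pm(b_i+x),\qquad \pm(b_i-x'),\qquad \pm(b_i+t)
\]
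are distinct unused flexible pairs, where $t$ runs over the values on the other neighbours of $v_i$. This uses $x$ and $x'$, and creates $2d_0$ tokens with sum $-d_0(x+x')$.

A \textbf{wheel} of order $k\in\{4,5\}$ consists of edges $u_iv_i$ and $u_i'v_i'$ ($i\in\mathbb Z_k$) with empty ends, where $u_i,u_i'$ are sites in $A$. The other neighbours of $u_i$ and $v_i$ get values in $[5\rho N,6\rho N]$. The other neighbours of $u_i'$ get the negatives of the values next to $u_i$. Those of $v_i'$ get the negatives of the values next to $v_{i+1}$.

Suppose we are given tokens $s_1,\dots,s_k$ with sum $s$, where $|s|\le4\rho N$ if $k=5$, and $s=0$ if $k=4$. We choose slots $r_1,\dots,r_k$ with sum $-s$, of the form
\[
(y_1,z,y_2,-z,y_3)\ \text{ if }k=5,\qquad (z,z',-z,-z')\ \text{ if }k=4.
\]
Here $z,z',y_j$ belong to distinct unused flexible pairs and have absolute value at most $4\rho N$. For $k=5$ we choose $z$, then $y_1$, then $y_2$, with $y_1,y_2$ within $\rho N$ of $-s/3$; this determines $y_3$. The sum of the $r_i$ over any nonempty proper cyclic interval is a nonconstant function of the free variables. So Lemma~\ref{lem:pattern} also lets us make each such sum avoid $O(1)$ prescribed values.

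Define $a_1=t$, $a_{i+1}=a_i+r_i+s_{i+1}$ and $b_i=s_i-a_i$. This is consistent around $\mathbb Z_k$. Put
\[
a_i,\ b_i,\ -a_i,\ -b_{i+1}\quad\text{on}\quad u_i,\ v_i,\ u_i',\ v_i'.
\]
Then $u_iv_i$ has slot $s_i$ and $u_i'v_i'$ has slot $r_i$. The other edges at these vertices use the pairs $\pm(a_i+c)$ and $\pm(a_i-s_i-c')$, where $c$ and $c'$ run over the values next to $u_i$ and $v_i$ respectively.

For fixed $i$ these are distinct forms in $t$, since $c+c'>|s_i|$. For different $i$ they are distinct by the choice of the $r_i$, and the same goes for the labels. For $|t|\le\rho N$ they are all at most $N/100$ in absolute value. So we can choose $t$ to make them distinct unused flexible pairs. A wheel of order $5$ thus replaces five tokens by the three tokens $-y_j$, which have the same sum. A wheel of order $4$ removes four tokens with sum zero.

\subsection{Putting the gadgets together}

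\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Build $m$ converters in each class, $2(1+d_0)m-2$ wheels of order $5$, and one wheel of order $4$. In each copy, completing them takes a number $k=O(m)$ of flexible pairs which is known in advance.

Treat each copy in turn. Write the number of its flexible pairs as $h+k$, and apply Lemma~\ref{lem:template}. Identify $W_2$ with the flexible pairs, and $W_1$ with $2h$ plain pairs in $[-N/100,N/100]$. Set all these pairs aside. For each vertex of $W$, build a selector for its neighbourhood. Altogether we use $O(qN)$ sites and elements.

Give the remaining nonempty vertices of $\cA$ plain values one at a time, with plain slots on the edges completed. Take each value between $\beta N$ and $2\beta N$ in absolute value. Choose its sign so that its contribution opposes the current value of $\sum(\deg(v)-2)x_v$. In the bare case this sum is always zero. In the leafy case it starts at $O(qN^2)$ and there are $\Omega(\gamma N)$ leaves to label, so it ends at $O(N)$.

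Let $X_0,Y_0,S_0$ consist of all elements used or set aside. Counting the elements needed by the gadgets gives (a). Set-aside elements come in pairs, and the values next to empty vertices come in pairs, except at neutral indices. There the two set-aside slots have sum $t_i+t_i'$. This gives (b).

For (c), split $X_1$ and $Y_1$ into sets $\{x,x'\}$ with $x+x'\neq0$, and give these to the converters. This leaves $4(1+d_0)m$ tokens with sum zero. While more than four remain, some five of them have sum at most $4\rho N$ in absolute value, as we see by choosing them greedily according to sign. Give these five to a wheel of order $5$. Give the last four tokens to the wheel of order $4$. In each copy, exactly $k$ flexible pairs have now been used, both members of each. The selectors use the remaining pairs of $W_1\cup W_2$ according to a perfect matching.
\end{proof}

\subsection{Cover-down and the proof of Lemma~\ref{lem:window}}

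The cover-down runs through a sequence of reserves, as in iterative absorption \cite{minimalist}.

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Apply Lemma~\ref{lem:absorb}. Obtain $X',Y',S'$ from $X\cap X^*$, $Y\cap Y^*$ and $S$ by deleting $X_0,Y_0,S_0$ and the reserves. By (a) and the choice of $m$, each of $|X'|$, $|Y'|$ and $|S'|/2$ is $(1-\gamma-\sum\lambda_r)N+O(N/L)$. Up to $O(N/L)$, these sizes agree with the numbers of vertices in each class of $\cN$ and half its number of edges. By (b), the sum condition in Lemma~\ref{lem:frac} holds too. Let $\mu$ be the distribution given by that lemma.

\emph{The nibble.} Label a piece of $\cN$ at random as follows. Draw the value of a root from the appropriate marginal of $\mu$. Then draw each child from $\mu$, conditioned on its parent. Every edge has distribution $\mu$, and every transition probability is $O(1/N)$.

Form a hypergraph whose vertices are the pieces of $\cN$ and the elements of $X',Y',S'$. A labelling of a piece gives a hyperedge, consisting of the piece and the elements used, and weighted by its probability. Discard labellings which repeat a label or slot. Also discard those in which a neighbour of $Z$ has absolute value more than $(1-\eta)N$. This loses total weight $O(\eta N/L)$.

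Every vertex has weight at most $1+O(1/L)$, and every two vertices have common weight $o(1)$. After rescaling, Theorem~\ref{thm:kahn} labels all but $O(\eta N/L)$ pieces of $\cN$ disjointly. It leaves $O(\eta N)$ elements of $X',Y',S'$ unused. Move the unlabelled pieces to $\cP_1$.

\emph{Residues.} At any stage, let
\[
E=\Theta_{d_0}-\sum(\deg(v)-d_0)x_v,
\]
where the sum is over the free vertices that have values so far. In the bare case $E=0$ throughout. In the leafy case $g\mid E$. In that case let $Q$ be the set of neighbours of half of the sites of $\cP_J$ in $A$, and let $d$ be their common degree. We keep these sites out of the covering steps below, and we label $Q$ last.

Every free degree occurs in $Z$ or $\cP_1$. So in the leafy case we can prescribe residues modulo $d-1$ for the non-leaves of $Z,\cP_1,\dots,\cP_J$ outside $Q$ such that $d-1$ divides $E$ once they are labelled. All choices below respect these residues, which Lemma~\ref{lem:pattern} allows.

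\emph{Cover-down.} Label $Z$ greedily from reserve $0$, using values in $[-\eta N,\eta N]$ and slots from the same reserve.

Now take $r=1,\dots,J$ in turn. Consider the unused elements outside $X_0,Y_0,S_0$ and outside reserves $r,\dots,J$. There are $O(p_{r-1}N)$ of them, each of absolute value at most $\rho_{r-1}N$. Assign a separate site $u$ of $\cP_r$ to each of them.
\begin{itemize}
\item For a label $x$, choose $u$ in the right class and put $x_u=x$. Give the neighbours of $u$ values within $\beta N$ of $-x/2$.
\item For a slot $s$, give $u$ and one of its neighbours values with sum $s$, both within $\beta N$ of $s/2$.
\end{itemize}
Then give the other vertices of $\cP_r$, except those in $Q$, values in $[-\beta N,\beta N]$. Every further label and slot needed is at most $(\rho_{r-1}/2+2\beta)N\le\rho_rN$ in absolute value. By Lemma~\ref{lem:pattern}, we can take them all from reserve $r$.

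In the leafy case it remains to label $Q$. By (b), $E$ is now the sum of the unused slots outside $S_0$, minus the sum of the unused labels outside $X_0,Y_0$, minus the sum of the values next to $Q$. These unused elements lie in reserve $J$. That reserve had sum $o(N^2)$ in each copy. We took from it $O(\lambda_JN)$ elements of size $O(\beta N)$ and $O(p_{J-1}N)$ others. Hence $E=O(\beta\lambda_JN^2)$.

We need the values on $Q$ to have sum $E/(d-1)$, so their average must be a number $\bar x=O(\beta N)$. Choose them from reserve $J$, one at a time, within $\beta N$ of $\bar x$. Go above or below $\bar x$ so as to keep the accumulated error at most $\beta N$. Choose the last two together, as forms $t$ and $c-t$, to get the exact sum. Now $E=0$.

\emph{Absorption.} Only the empty vertices of $\cA$ remain. Let $X_1,Y_1,S_1$ be the unused elements outside $X_0,Y_0,S_0$. They lie in reserve $J$, and by (a) their sizes are $2m,2m,4m$. By (b),
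\[
\sum S_1-d_0\Bigl(\sum X_1+\sum Y_1\Bigr)=E=0.
\]
So (c) completes the solution.
\end{proof}

\section{Joining the windows}\label{sec:chain}

\subsection{The first slots}

\begin{lemma}\label{lem:start}
For integers $\sigma\ge2$ and $D\ge10\sigma$ there is $f$ with the following property. For $n\geq10f$ there is an injectively labelled forest $H$, consisting of $\sigma$ paths whose edges join left to right, such that:
\begin{itemize}
\item its slots are exactly $0,\dots,2f+\sigma-1$;
\item its inner vertices have exactly the depths $0,\dots,f-1$ on each side;
\item one end has depth $f+\sigma$, and the other ends have depths in $[f+D,2f]$.
\end{itemize}
\end{lemma}

\begin{proof}
Give left depth $x$ the position $2x$ and right depth $x$ the position $2x+1$. An edge from position $z$ to position $2s+1-z$ has slot $s$. Put $2f=4^\sigma D$ and $s_j=2f-4^{\sigma-j}D$ for $0\le j<\sigma$.

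Start with the path through positions $0,1,\dots,2f-1$, and delete its edges with slots $s_1,\dots,s_{\sigma-1}$. We extend each of the $2\sigma$ ends by one edge. For $1\le j<\sigma$, use slot $s_j$ at position $s_{j-1}$. The new vertex has position $2f+1+2\cdot4^{\sigma-j}D$. At the remaining $\sigma+1$ ends use the slots $2f-1,\dots,2f+\sigma-1$, with the last of them at position $2f-1$. That edge reaches depth $f+\sigma$. The others reach positions within $2\sigma$ of $2f+4^iD$ for $1\le i<\sigma$. There is one for each $i>1$, and there are two of opposite parity for $i=1$. So all new positions are distinct.
\end{proof}

\subsection{Windows and plans}

Take $\delta$ from Lemma~\ref{lem:window}, let $1/n\ll1/D\ll1/\sigma\ll\xi\ll\delta$, and take $f$ and $H$ from Lemma~\ref{lem:start}. Put $i_0=\lceil\xi^{-2}\rceil$, $f_{-1}=f$, and $f_i=f+\sigma i(i+1)$ for $0\le i\le i_0$.

A \textbf{pace} is an $O(\xi^2)$-Lipschitz function $U\ge\sigma i_0$ on $[f_{i_0},n/2]$ with $U(f_{i_0})=(2+O(\xi))\sigma i_0$. Given a pace, put $f_{i+1}=f_i+\lfloor U(f_i)\rfloor$ for $i\geq i_0$, as long as $n/2-f_i\ge U(f_i)/\xi$. Then take about $1/\xi$ further steps, equal up to $O(1)$, so as to finish with $f_w+f_{w+1}=n$. Write
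\[
u_i=f_{i+1}-f_i,\quad t_i=\frac{f_i+f_{i+1}}2,\quad c_i=\frac{f_{i-1}+f_{i+1}}2,\quad N_i=t_i-t_{i-1}.
\]
For $i<i_0$ we have $u_i=2\sigma(i+1)$. For $i\ge i_0$, both $u_i$ and $u_{i-1}$ equal $(1+O(\xi))U(t_i)$.

For $0\le i\le w$, \textbf{window $i$} consists of the depths in $[f_{i-1},f_{i+1})$ and the slots in $[2t_{i-1}+\sigma,2t_i+\sigma)$. Both intervals have length $2N_i\geq 2\sigma$. The first has midpoint $c_i$. The second has midpoint
\[
2c_i+\sigma-(u_i-u_{i-1})/2=2c_i+O(\xi N_i).
\]

\begin{definition}
A \textbf{plan} for $T$ consists of a pace and the following data. There is a set $R$ of \textbf{fixed} vertices, containing a copy of $H$, with sides and distinct labels extending those of $H$. The edges of $T[R]$, called \textbf{explicit}, have distinct slots. The other edges are divided into forests $F_0,\dots,F_w$ of maximum degree at most $\Delta$. Each vertex outside $R$ has a side and has all its edges in one forest. Every edge of every $F_i$ joins left to right. Finally, for each $i$:
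\begin{enumerate}[label=(P\arabic*)]
\item the fixed vertices of $F_i$ have depths within $0.7N_i$ of $c_i$;
\item $O(\xi N_i)$ fixed vertices and explicit slots lie in window $i$;
\item on each side, the number of free vertices in $F_0,\dots,F_i$ plus the number of fixed vertices with depth in $[f,t_i)$ is $t_i-f+O(\xi N_i)$;
\item the number of edges in $F_0,\dots,F_i$ plus the number of explicit slots in windows $0,\dots,i$ is $2(t_i-f)+O(\xi N_i)$.
\end{enumerate}
\end{definition}

For $v\in R$, let $x_v$ be its depth, and let $k_v$ be $2$ minus the number of non-explicit edges at $v$. The \textbf{potential} of the plan is
\begin{equation}\label{eq:psi}
\Psi(t)=(2\sigma+1)(t-f)+\sum_{s}(2t-s)_+-\sum_{v}k_v(t-x_v)_+ .
\end{equation}
Here $s$ runs over the explicit slots outside $H$, and $v$ over the fixed vertices other than the inner vertices of $H$.

\begin{lemma}\label{lem:plan}
A tree with a plan is graceful in each of the following cases.
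\begin{enumerate}[label=(\roman*)]
\item Each $F_i$ has at least $2\alpha N_i$ free leaves on each side. Either all degrees in $T$ are odd, or $F_w$ has a free vertex of even degree.
\item All free vertices have degree $2$, and each explicit edge joins a left vertex to a right vertex with a larger label. For all $i$ we have $\Psi(t_i)=u_i^2/2+O(\xi N_i^2)$. Finally,
\begin{equation}\label{eq:mod4}
\sum_{\deg(v)\ne2}(\pm\deg(v)-2)\psi(v)\equiv-\binom n2\pmod4,
\end{equation}
where the sign is $+$ on the right and $-$ on the left.
\end{enumerate}
\end{lemma}

\begin{proof}
Colour the labels $0$ or $1$ independently at random. Offer to window $i$ the left labels of colour $i$ and the right labels of colour $i+1$ (modulo $2$) whose depths lie in the window. Since $f_w+f_{w+1}=n$, each label not used by an inner vertex of $H$ is offered exactly once.

For each window fix integers $N=(1+O(\xi))N_i$ and $c,c'=c_i+O(\xi N_i)$. We subtract $c$ from left depths, $c'$ from right depths, and $c+c'$ from slots. We choose these integers so that $[-N,N]$ then contains the window with a sufficient margin $O(\xi N_i)$. The exception is the top of the last slot interval, where we arrange that $c+c'+N=n-2$. The two colour classes used by a window give a random pair. It follows the second model for $i=w$ and the first model otherwise.

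For each $i$, consider the event that all of the following hold:
\begin{itemize}
\item the conclusion of Lemma~\ref{lem:window} holds for this random pair;
\item on each side, the colours are balanced to within $\xi N_i$ in every interval of depths in window $i$;
\item for each $d$ with $1\le|d|\le N_i/100$, at least $N_i/100$ labels $x$ within $u_i/4$ of $t_i$ have colour $i$ while $x+d$ has colour $i+1$.
\end{itemize}
This event has probability $1-o(1)$ as $\sigma\to\infty$, and it is mutually independent of all but $O(1)$ of the others. By the local lemma, we can fix a colouring for which all these events hold.

Let $S_0,S_1,\dots$ be consecutive blocks of the slots not used by explicit edges, with $|S_i|=e(F_i)$. Let $X_i,Y_i$ be the depths of the unused left and right labels offered to window $i$. By (P2) and (P3), we can give these sets the correct sizes by moving $O(\xi N_i)$ labels with depths in $[f_i,f_{i+1})$ between windows $i$ and $i+1$, for each $i<w$. For $i=w$ we move labels between the two sides instead. By (P1)--(P4), each window is now an instance meeting the size conditions of Lemma~\ref{lem:window}.

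It remains to adjust $\Theta^{(i)}$, the value of $\Theta_{d_0}$ for window $i$. The condition on it is unaffected by the translation above, so we compute it using depths. An \textbf{exchange} at $i$ swaps the roles of two labels $x,x+d$ as in the third item above. For $i<w$ it increases $\sum X_i$ by $d$ and decreases $\sum X_{i+1}$ by $d$. For $i=w$ it increases $\sum X_w+\sum Y_w$ by $2d$. We may make $O(\xi N_i)$ exchanges at each $i$, with any distances $|d|\le N_i/100$.

\emph{Case (i).} For $i=0,\dots,w-1$ in turn, use one exchange to make $\Delta!$ divide $\Theta^{(i)}$, and solve window $i$. In the last window, one exchange makes $g$ divide $\Theta^{(w)}$ provided that $g$ is odd or $\Theta^{(w)}$ is even. If $F_w$ has a free vertex of even degree, then $g$ is odd.

Otherwise all degrees in $T$ are odd. Assign $X_w,Y_w$ to the free vertices of $F_w$ arbitrarily. The sum of all differences in $T$ is then congruent modulo $2$ to $\sum_v\psi(v)=\binom n2=1+\dots+(n-1)$. The edges outside $F_w$ use exactly the slots outside $S_w$. So $\sum_{uv\in F_w}(x_u+x_v)\equiv\sum S_w\pmod2$, which says that $\Theta^{(w)}$ is even.

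\emph{Case (ii).} We estimate $E_i=\Theta^{(0)}+\dots+\Theta^{(i)}$. Measure depths from $f$ and slots from $2f$, and write $t=t_i$. The sizes of the sets are correct, so
\[
-E_i=\sum_{s\in S_0\cup\dots\cup S_i}(2t-s)-\sum_v\deg_{F_0\cup\dots\cup F_i}(v)\,(t-x_v).
\]
The slots in the first sum are the non-explicit ones from $\sigma$ to $2t+\sigma+O(\xi N_i)$. Hence that sum is
\[
2t^2-(2\sigma-1)t-\sum_{s\text{ explicit, not in }H}(2t-s)_++O(\xi N_i^2).
\]
On each side, the labels offered to windows $0,\dots,i$ have all depths below $t-u_i/2$, and an evenly spread half of the next $u_i$ depths. Over these labels,
\[
\sum(t-x)=t^2/2+t/2-u_i^2/8+O(\xi N_i^2).
\]
Each has weight $2$, reduced by $k_v$ if it belongs to a fixed vertex $v$. By (P1) and (P2), the exceptions to this rule are $O(\xi N_i)$ labels within $O(N_i)$ of $t$. So the second sum is
\[
2t^2+2t-u_i^2/2-\sum_v k_v(t-x_v)_++O(\xi N_i^2).
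\]
Therefore $E_i=\Psi(t_i)-u_i^2/2+O(\xi N_i^2)=O(\xi N_i^2)$.

For $i<w$, make $E_i$ even by swapping, if necessary, two slots of opposite parity near the boundary between $S_i$ and $S_{i+1}$. Then $O(\xi N_i)$ exchanges make $E_i=0$. These operations change no other $E_j$. For the last window, summing over all edges of $T$ gives
\[
E_w=\sum_v\pm\deg(v)\psi(v)-\binom n2 ,
\]
for any assignment of the free labels to their sides and windows. Since $\pm2\equiv2\pmod4$ and $\sum_v\psi(v)=\binom n2$, condition \eqref{eq:mod4} says that $4\mid E_w$. So exchanges make $E_w=0$ too, and all the instances are bare.

In both cases Lemma~\ref{lem:window} solves every window, and the solutions together form a graceful labelling.
\end{proof}

\section{Constructing plans}\label{sec:cases}

\subsection{Trees with many leaves}

\begin{proof}[Proof of Proposition~\ref{prop:many}]
Put $\alpha=\eps/10$, and choose $L'$ with $1/\sigma\ll1/L'\ll\xi$. Use the pace $U(t)=2(t-f)/i_0$. Then $N_i=\Omega(\xi^2(t_i-f))$ for all $i$, and $\sum_i1/N_i=O(\xi^{-2}/\sigma)$.

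If $T$ has a vertex of even degree, fix one and call it $z$. As $n$ is large, $T$ has a path much longer than $H$. So we can embed $H$ as an induced subgraph at distance at least $2$ from $z$. Delete $O(n/L')$ edges, none of them at $z$, to split $T-H$ into subtrees of order at most $L'$. Let $R$ consist of $V(H)$, the neighbours of $H$, and the ends of the deleted edges.

Assign the subtrees which contain $z$ or a neighbour of $H$ to window $w$. Their total order is bounded independently of $n$. Assign each other subtree independently to window $i$ with probability $N_i/(n/2-f)$. Give every subtree a uniformly random one of its two proper assignments of sides. Let $F_i$ consist of the non-explicit edges in the subtrees assigned to window $i$.

Each subtree changes any of the counts below by $O(L')$. By Chebyshev's inequality and a union bound, with positive probability the following hold for all $i$.
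\begin{itemize}
\item The subtrees in windows $0,\dots,i$ have $t_i-f+O(\xi N_i)$ vertices on each side, and $2(t_i-f)+O(\xi N_i)$ edges.
\item They contain at most $\xi^4(t_i-f)$ fixed vertices.
\item The forest $F_i$ has at least $2\alpha N_i$ free leaves on each side.
\end{itemize}

Label $R\setminus V(H)$ greedily in order of windows, giving the vertices assigned to window $i$ depths within $N_i/10$ of $c_i$. The new edges automatically avoid the slots of $H$. When window $i$ is processed, the other labels and slots already used exclude only $O(\xi N_i)$ choices for each vertex. So the greedy choice is possible.

An explicit edge outside $H$ with slot $s<n/3$ joins a left and a right vertex outside $H$. Both have depth at least $f$, and hence at most $s-f$. So there are $O(\xi N_i)$ explicit slots in windows $0,\dots,i$. For windows which reach slot $n/3$, this bound follows from the total number of explicit edges. Apart from one, the ends of $H$ lie in windows with $N_i=\Omega(\xi^2D)\gg\sigma/\xi$. Thus (P1)--(P4) hold, and Lemma~\ref{lem:plan}(i) applies.
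\end{proof}

\subsection{Trees with few leaves}\label{sec:few}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Use Section~\ref{sec:chain} with $\Delta=2$, and choose $\eps\ll1/\Lambda\ll1/f$. We may assume that $T$ has at least two leaves, so $n\ge2/\eps$ is large.

\medskip\noindent\textbf{Step 1: gaps.}
Consider the maximal paths consisting of vertices of degree $2$ in $T$. Those with at least three vertices are \textbf{gaps}, except that we split a longest one into three gaps of almost equal length by removing two edges. Let $P$ be the middle one. The ends of gaps are \textbf{terminals}.

Contract each gap to a point, obtaining a tree $T^*$ rooted at $P$. We call its vertices \textbf{nodes}. It has $M\le10\eps n$ nodes, and no path of four nodes of degree $2$. Call a gap \textbf{long} if it has at least $n/100M$ edges. The gap $P$ and its two neighbours are long, and the gaps that are not long have total length at most $n/100$.

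We distinguish two cases.
\begin{itemize}
\item If $M\ge\xi^2\sqrt n$, put $T'=T^*$.
\item If $M<\xi^2\sqrt n$, choose on each side of $P$ a long gap as far from $P$ as possible, and call these gaps $Q,Q'$. Obtain $T'$ by deleting their descendants. The deleted nodes represent at most $n/50$ vertices of $T$.
\end{itemize}
The gaps $Q,Q'$ are at most about three times as long as $P$. So in both cases the long gaps of $T'$ other than $Q,Q'$ have total length at least $n/8$.

Put $M_j=10^{10}\cdot100^j$ and $\theta_j=\Lambda(M_0^2+M_j)$. Let $j^*\ge0$ be minimal with $M_{j^*}\ge|T'|$. Then $\theta_{j^*}\le n/1000$.

Place the paths of $H$ along $P$. This replaces $P$ by $\sigma+1$ smaller gaps, whose new terminals are the ends of $H$. Give all but the last of these gaps length $10\theta_0$ or $10\theta_0+1$, so that the sides in $H$ extend to a bipartition of $T$. This bipartition defines the sides of all vertices. Arrange that the last gap begins at the end of $H$ with depth $f+\sigma$. This gap contains most of $P$. In $T^*$ we continue to treat $P$ as one node with its two original terminals.

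\medskip\noindent\textbf{Step 2: layers.}
Take nested connected sets $B_j$ of $M_j$ nodes of $T'$ containing the root, for $j<j^*$. Let $B_j^\circ$ consist of those which are not leaves of $T'$. Together with its neighbours, $B_j^\circ$ spans a tree which contains $B_j$ and has no path of four nodes of degree $2$. At least one eighth of the nodes of this tree are leaves. So we can choose a set $B_j'$ of $M_j/8$ neighbours of $B_j^\circ$ outside $B_j^\circ$. Put
\[
C_j=B_j^\circ\cup\bigcup_{l<j}(B_l\cup B_l')\quad(j<j^*),\qquad C_{j^*}=V(T').
\]
These sets are nested and connected, and $|C_j|\le2M_j$. For $j<j^*$, at least $M_j/12$ edges join $C_j$ to $C_{j+1}\setminus C_j$.

\textbf{Layer $j$} consists of the vertices and terminals represented by $C_j\setminus C_{j-1}$. For $Q$ and $Q'$ we include only the terminal nearer to $P$. In the second case there is also a \textbf{late layer}. It contains the far terminals of $Q,Q'$ and the vertices and terminals represented by the deleted nodes.

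We open some gaps early, to ensure that there are enough edges for the windows. For $j=0,\dots,j^*-1$, consider the gaps other than $Q,Q'$ whose terminals are in layers up to $j$, including $P$. While their total length is less than $10\theta_{j+1}$, choose another long gap of $T'$, different from $Q,Q'$. Shorten it by one vertex at each end, and put its new terminals in layer $j$. Its old terminals stay in their layer. The number $\varphi_j$ of gaps opened early by stage $j$ satisfies
\[
\varphi_j\le1+1000\,\theta_{j+1}M/n\le10^{-8}M_j .
\]

Prescribe residues modulo $4$ for the labels of the vertices of degree other than $2$ so that \eqref{eq:mod4} holds. This is possible because a leaf has an odd coefficient. Label the layers in order, using depths $\theta_j+O(M_j)$ in layer $j$ and $0.4n+O(M)$ in the late layer. In each layer, label the new terminals first, and then the other vertices in order of distance from $P$. Each vertex has at most two labelled neighbours when it is reached. So we can greedily keep labels and slots distinct.

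\medskip\noindent\textbf{Step 3: the potential.}
The edges outside the gaps will be the explicit edges. A terminal has $k_v=1$, and any other vertex labelled so far has $k_v=2$. All vertices fixed later will have $k_v=0$, so \eqref{eq:psi} is already determined. Let $\nu(t)$ count the slots $s\le2t$ and the labelled vertices of depth at most $t$ which occur in \eqref{eq:psi}.

\begin{claim}\label{claim}
On $[f_{i_0},n/2]$ we have $\Psi>0$, and $U=\sqrt{2\Psi}$ is a pace satisfying
\[
\sigma+\nu(t+10U(t))=O(\xi^2U(t)).
\]
In the second case, $O(\sqrt n)$ windows occur before depth $0.4n$.
\end{claim}

\begin{proof}
On $[f,f+D]$ we have $\Psi(t)=2\sigma(t-f)+O(\sigma)$. There are $2\sigma$ ends of $H$, so $\Psi$ has slope at least $1$ until layer $0$ is reached. This gives the required bounds for $t\le\theta_0/2$, and shows that $\Psi=\Omega(\Lambda M_0^2)$ on $[\theta_0/2,\theta_0]$.

For the moment, move each vertex of layer $j$ to depth $\theta_j$, and those of the late layer to depth $0.4n$, adjusting the slots accordingly. After all ends of $H$, the slope is
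\[
\Psi'(t)=1+2\,\#\{s\le2t\}-\sum_{v\text{ in a layer},\ x_v\le t}k_v .
\]
First ignore the early openings. Each node contributes at most $2$ to the last sum. For $\theta_j<t<\theta_{j+1}$, the $|C_j|-1$ edges inside $C_j$ have slots at most $2t$. In the second half of this interval, so do at least $M_j/12$ further edges.

An early opening changes the slope by $-2$ at the new terminals, by $+4$ at the two new explicit slots, and by $-2$ at the old terminals, in that order. Hence $\Psi'\ge-1-2\varphi_j$ throughout $(\theta_j,\theta_{j+1})$, and $\Psi'\ge M_j/6-1-2\varphi_j$ in its second half. The interval has length $99\Lambda M_j$. By induction, $\Psi(\theta_j)\ge10^{-4}\Lambda M_j^2$ for $j\le j^*$, and $\Psi\ge10^{-5}\Lambda M_j^2$ on $[\theta_j,\theta_{j+1}]$ for $j<j^*$.

In the first case, the slope after $\theta_{j^*}$ is $1+2(M-1)-2M=-1$. Also $\Psi(\theta_{j^*})\ge10^{-4}\Lambda\xi^4n\ge n$. So $\Psi$ stays above $\Psi(\theta_{j^*})/2$ until depth $n/2$.

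In the second case, two terminals are postponed to the late layer. The slope is therefore $+1$ from $\theta_{j^*}$ to $0.4n$, and $-1$ afterwards. So $\Psi=\Omega(\Lambda M_{j^*}^2+t-\theta_{j^*})$ for $t\ge\theta_{j^*}$.

Restoring the true depths changes $\Psi$ by $O(M_j^2)$ on $[\theta_j,\theta_{j+1}]$. After $\theta_{j^*}$ it changes $\Psi$ by $O(M_{j^*}^2)$, plus $O(M^2)$ once the late layer is reached. So these lower bounds remain valid up to constant factors.

An explicit edge whose later end is in layer $l$ has slot at least $2\Lambda M_0^2+\Lambda M_l-O(M_l)$. Hence, for $t\in[\theta_j,\theta_{j+1}]$, the ordinary layers contribute $O(M_j+U(t)/\Lambda)=O(U(t)/\sqrt\Lambda)$ to $\nu(t+10U(t))$. The same bound holds on $[\theta_0/2,\theta_0]$ and after $\theta_{j^*}$. As $U=O(\sqrt{Mn})$, the late layer contributes only when $t\ge n/3$. There it adds $O(M)=O(\xi^2U(t))$. This proves the bound on $\nu$.

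Since $|U'|=|\Psi'|/U=O((\sigma+\nu)/U)=O(\xi^2)$, the function $U$ is a pace. Finally, consider the second case. There are $O(\theta_0+\sqrt\Lambda\log n)$ windows before $\theta_{j^*}$. There are $O(\sqrt n)$ after it, because $U(t)=\Omega(\sqrt{t-\theta_{j^*}})$.
\end{proof}

\noindent\textbf{Step 4: the forests.}
Use the pace from Claim~\ref{claim}. A terminal in layer $j$ becomes \textbf{active} in the window $i$ with $t_{i-1}\le\theta_j<t_i$. For terminals in the late layer we use $0.4n$ in place of $\theta_j$. For ends of $H$ we use their depths, except that the end of depth $f+\sigma$ is active from window $0$.

We build $F_0,F_1,\dots$ in turn. At each stage, the unallocated part of a gap is a path. From every active end of such a path, give $F_i$ a subpath with at least two edges. Its other end is a \textbf{cut vertex}, which is active in window $i+1$. If both ends are active we may instead take the whole path, and we do so when it has at most ten edges. We never leave a path with fewer than two edges. Choose the lengths so that
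\[
e(F_0)+\dots+e(F_i)=2(t_i-f)+O(\nu_i),\qquad\text{where }\nu_i=\nu(f_{i+1})+1 .
\]
The last forest takes all remaining edges.

Two points need checking. First, a gap with only one active terminal must not run out. This concerns only the gaps inside $P$, before depth $\theta_0$, and the gaps $Q,Q'$, before depth $0.4n$. We hold back two edges of such a gap for each window in which it waits. This is possible: the gaps inside $P$ have length at least $10\theta_0$, and $Q,Q'$ have length at least $\sqrt n/100\xi^2$.

Second, there must be enough edges. Before $\theta_0$, the last gap of $P$ suffices. Between $\theta_j$ and $\theta_{j+1}$, the early openings provide enough. After $\theta_{j^*}$, all gaps are available in the first case. In the second case at least $0.9n$ edges are available before depth $0.4n$, and all are available afterwards. The gaps have $n-2f-O(M+\sigma)$ edges in total, which is enough for every $i<w$ and gives the required count for $i=w$.

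Fix the $O(\nu_i)$ cut vertices between $F_i$ and $F_{i+1}$ at unused depths $t_i+O(\nu_i)$ on their sides. This creates no explicit edges.

We have $\nu_i=O(1)$ for $i<i_0$, and $\nu_i=O(\xi^2N_i)$ for $i\geq i_0$ by Claim~\ref{claim}. For $i\ge1$, both $t_{i-1}$ and $t_i$ are within $2N_i/3$ of $c_i$, and $t_0=c_0=f+\sigma$. This gives (P1) and (P2). The union $F_0\cup\dots\cup F_i$ consists of $O(\nu_i)$ paths, so its two sides have the same size up to $O(\nu_i)$. This gives (P3) and (P4).

For $i<i_0$ we have $\Psi(t_i)=2\sigma^2(i+1)^2+O(\sigma)=u_i^2/2+O(\sigma)$. For $i\ge i_0$ we have $u_i=(1+O(\xi))\sqrt{2\Psi(t_i)}$. All hypotheses of Lemma~\ref{lem:plan}(ii) hold, so $T$ is graceful.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

\subsection{Ordered labellings}
In the labelling given by Theorem~\ref{thm:few}, every left vertex has a smaller label than each of its neighbours. It is therefore a near $\alpha$-labelling in the sense of El-Zanati, Kenig and Vanden Eynden \cite{ekv}. The proof of Proposition~\ref{prop:many} does not give this, because it reverses the sides of some subtrees. A window lemma for forests with unequal classes might remove this step.

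\subsection{Large degrees}
We have not proved Conjecture~\ref{conj} for all large trees. Our theorems leave out trees which have both linearly many leaves and large maximum degree. A vertex of very large degree cannot have all its edges in one narrow window. Treating those edges as explicit works only when there are few of them. It would be interesting to find a window lemma in which a few fixed vertices may carry a constant proportion of the edges.

\end{document}
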